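# The images of the SO(3) quantum representations at every odd level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the closure of the image of every SO(3) Witten–Reshetikhin–Turaev representation, for all odd levels, all genera and all colours. The image is dense in the projective unitary group, except for the closed torus and one icosahedral family of four-holed spheres. In particular, these representations are irreducible for every surface other than the closed torus. The main step is a monodromy theorem for coloured higher Lawrence–Krammer–Bigelow representations at roots of unity.

## 1. Introduction

Let $r\ge5$ be odd. Let $\Sigma$ be a closed connected oriented surface of genus $g$ with $n$ marked points, coloured by $c_1,\dots,c_n\in\{0,2,\dots,r-3\}$. The SO(3) TQFT gives a projective unitary representation $V(\Sigma)$ of the pure mapping class group [BHMV]. Points of colour $0$ can be erased. The first questions about $V(\Sigma)$ are whether it is irreducible and what the closure of its image is.

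**Previous results.** For *prime* $r$, irreducibility is due to Roberts [Ro] for closed surfaces and to Kuperberg–Ming [KM] for arbitrary colours. For prime $r$, density was proved by Larsen–Wang [LW] for closed surfaces of genus at least $2$. Detcherry–Godfard–Santharoubane [DGS] recently extended this to all colours in genus at least $3$, and to many cases in genus $1$ and $2$.

At composite levels only special cases were known:

- Korinman [Kor] decomposed the genus $2$ representation when $r$ is a product of two primes.
- Koberda–Santharoubane [KS] proved irreducibility when some point carries the fundamental SU(2) colour.
- Density was known for the Jones and BMW representations of braid groups [FLW, LRW].

The difficulty is that at composite levels the eigenvalues of a Dehn twist no longer separate the colours.

**Theorem A.** *Let $r\ge5$ be odd, let all colours be nonzero, and suppose $\dim V(\Sigma)\ge2$. The image of the pure mapping class group is dense in $PU(V(\Sigma))$, with exactly two exceptions.*

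1. *$\Sigma$ is the torus without marked points. The image is finite.*
2. *$\Sigma$ is a sphere with four marked points, $r=15\varrho$, and, up to order and individual signs, the residues $c_i+1$ modulo $r$ are*
$$(2,\,3\varrho,\,5\varrho,\,6\varrho)\quad\text{or}\quad(\varrho+1,\,2\varrho+1,\,4\varrho+1,\,8\varrho+1).$$
*Then $\dim V(\Sigma)=2$ and the image is the icosahedral group.*

Finiteness in case 1 is classical. We call the representations in case 2 *icosahedral*.

**Corollary B.** *For every odd $r\ge 5$, every nonzero $V(\Sigma)$ is irreducible, except possibly that of the torus without nonzero colours.*

In genus zero these representations come from the coloured higher Lawrence–Krammer–Bigelow (LKB) representations $W_{n,l}$. The space $W_{n,l}$ consists of the highest weight vectors of weight $\sum\lambda_i-2l$ in a tensor product of $U_q(\mathfrak{sl}_2)$ Verma modules with highest weights $\lambda_1,\dots,\lambda_n$. Jackson–Kerler [JK] and Lacabanne–Tubbenhauer–Vaz [LTV] proved generic simplicity, the latter for the pure braid group. The behaviour at special parameters is raised as a problem in [LTV]. Our proof works at such parameters, and it also strengthens the generic statement.

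**Corollary C.**

1. *For odd $k$, pure braiding of $SU(2)_k$ anyons of arbitrary spins is dense on each fusion space, apart from the icosahedral exception.*
2. *For $n\ge3$ and all $l$, the pure braid group is Zariski dense in $PGL(W_{n,l})$ at generic parameters. This already holds for transcendental $q$ and integers $\lambda_i\ge l$.*

We do not treat the SU(2) theory at even $r$, where reducibility does occur [BHMV, AF].

**Method.** The representation of a four-holed sphere is the monodromy of a Selberg-type integral. Since $r$ is odd, doubling all exponents of the integrand is a Galois conjugation. We double until the monodromy first fails to be unitary. At that moment an extreme Hodge bundle is a line that generates the whole local system, and this determines the monodromy group. An induction by cutting then handles larger surfaces.

Galois conjugates are a classical tool for hypergeometric groups [BH]. Hodge numbers of conformal blocks were computed in [Go, BFM]. We need the position of the Hodge filtration, and we determine it directly. The final induction follows the pattern of [FLW, KM].

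**Conventions.** Put $\mathbf e(x)=\exp(2\pi\sqrt{-1}\,x)$. A projective representation is *dense* if its image is Zariski dense in $PGL$. This property is Galois invariant, and for unitary representations it is equivalent to density in $PU$. Write $V\sim V'$ if $V'$ is projectively isomorphic to $V$ or to $V^*$.

We use two facts about an irreducible Lie subalgebra $\mathfrak g\subset\mathfrak{sl}(V)$.

- **(L1)** If $\mathfrak g$ contains a nilpotent of rank one, it is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$ [Ka2, Ch. 1].
- **(L2)** If $\mathfrak g$ contains a nilpotent with a single Jordan block, it is $\mathfrak{sl}(V)$ or preserves a nondegenerate bilinear form [Ka1, Ch. 11].

## 2. Monodromy of Selberg local systems

### 2.1. The local system

Fix $l\ge1$ and put $L=l+1$. Let $\gamma,\mu_1,\dots,\mu_4$ satisfy $\sum\mu_i=2+2(l-1)\gamma$. For $z\ne0,1,\infty$ put $(z_1,z_2,z_3,z_4)=(0,z,1,\infty)$. Let $Y_z$ be the space of $l$ distinct ordered points of $\mathbb P^1\setminus\{z_1,\dots,z_4\}$, and let $X_z=Y_z/S_l$. The form
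$$\omega=\prod_{a<b}(t_a-t_b)^{-2\gamma}\prod_{a=1}^l\prod_{i=1}^3(t_a-z_i)^{\mu_i-1}\,dt_1\wedge\dots\wedge dt_l$$
is a top-degree form on $X_z$ with coefficients in a rank one local system $\mathcal L$. It has monodromy $-\mathbf e(-\gamma)$ around the discriminant and $\mathbf e(\mu_i)$ around $z_i$. Consider the conditions

- **(C)** $j\gamma\notin\mathbb Z$ for $1\le j\le l$, and $\mu_i-j\gamma\notin\mathbb Z$ for $0\le j<l$;
- **(N)** $\mu_i+\mu_{i'}-j\gamma\notin\mathbb Z$ for $i\ne i'$ and $0\le j\le2l-2$.

**Lemma 2.1.** *Under (C), the map $H^l_c(X_z,\mathcal L)\to H^l(X_z,\mathcal L)$ is an isomorphism of spaces of dimension $L$.*

*Proof.* Compactify $X_z$ by $\operatorname{Sym}^l\mathbb P^1$. Near a boundary point, $X_z$ is homotopy equivalent to a nonempty product of classifying spaces of Artin groups of types $A_{j-1}$ and $B_j$, with $j\le l$.

The Salvetti complex with rank one coefficients has a generator for each set $J$ of Coxeter generators. Its differential has coefficients $\pm P_J/P_{J\setminus\{s\}}$, where $P_J$ is the weighted Poincaré polynomial [CMS]. Here each $P_J$ is a product of factors
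$$\frac{1-\mathbf e(-j\gamma)}{1-\mathbf e(-\gamma)}\quad(1\le j\le l),\qquad 1-\mathbf e(\mu_i-j\gamma)\quad(0\le j<l).$$
These are nonzero. Rescaling the generators turns the complex into the augmented chain complex of a simplex, which is acyclic.

Hence $H_c^*=H^*$. Since $X_z$ is affine, this cohomology is concentrated in degree $l$. Finally, $\chi(X_z)=\binom{-2}{l}=(-1)^lL$. ∎

These spaces form a local system $\mathbb V$ on $\mathbb P^1\setminus\{0,1,\infty\}$. It depends only on the numbers $\mathbf e(\gamma)$ and $\mathbf e(\mu_i)$, compatibly with Galois conjugation. Its dual has parameters $(-\gamma,1-\mu_i)$. For rational parameters, Lemma 2.1 shows that $\mathbb V$ is a polarized complex variation of Hodge structure of weight $l$.

Write $\nabla$ for the Gauss–Manin derivative in $z$. The *exponents* of a section at a cusp are the orders of vanishing of its pairings with nonzero multivalued flat covectors. Those of a line subbundle are defined up to a common translation. The following computation is essentially known [Mi, FR].

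**Lemma 2.2.** *Assume (C) and (N), and put $\rho_j(x)=j(x-1)-j(j-1)\gamma$ for $0\le j\le l$. The local monodromies are diagonalizable. The exponents of $\omega$ at $0,1,\infty$ are, respectively,*
$$\rho_j(\mu_1+\mu_2),\qquad\rho_j(\mu_2+\mu_3),\qquad l(1-\mu_2)+\rho_j(\mu_2+\mu_4).$$
*The classes $\omega,\nabla\omega,\dots,\nabla^l\omega$ form a basis of every fibre.*

*Proof.* Integrate over the locally finite cycle with $j$ points in $(0,z)$ and $l-j$ points in $(1,\infty)$. When the integral converges, rescaling the first $j$ variables shows that it equals $z^{\rho_j(\mu_1+\mu_2)}$ times a function holomorphic at $0$. Up to a nonzero constant, the value of that function at $0$ is $S_j(\mu_1,\mu_2)S_{l-j}(\mu_3,\mu_4)$, where Selberg's formula gives
$$S_j(x,y)=\prod_{a=0}^{j-1}\frac{\Gamma(x-a\gamma)\,\Gamma(y-a\gamma)\,\Gamma(1-(a+1)\gamma)}{\Gamma(x+y-(j+a-1)\gamma)\,\Gamma(1-\gamma)}.$$
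By Lemma 2.1, the period is holomorphic in the complex parameters satisfying (C). The description therefore holds for all of them. Under (C) and (N), the leading coefficients are nonzero and the $L$ exponents are distinct. The other two cusps are treated in the same way.

The sum of all $3L$ exponents is $\binom L2$. Thus the orders of the Wronskian at the cusps sum to zero, and it has no other zeros. ∎

### 2.2. The monodromy theorem

Take positive rational numbers $p,\nu_1,\dots,\nu_4$ with $\sum\nu_i=2p$. Put
$$\gamma=\frac1{l-1+p},\qquad\mu_i=(l-1+\nu_i)\gamma,\qquad\kappa=\max_i\nu_i-p,$$
and put $a_i=\nu_i+\nu_4-p$ for $i=1,2,3$. Call these parameters *regular* if:

- either $p>1$, or $p<1$ and $l\ge3$;
- $\kappa\notin\{0,1,\dots,l-1\}$;
- no $a_i$ is an integer of absolute value less than $l$.

Regular parameters satisfy (C) and (N), because all the numbers in those conditions lie in $(0,2)\setminus\{1\}$. Up to translation, the exponents of $\omega$ at the three cusps are
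$$\gamma(a_iu-u^2),\qquad u=-\tfrac l2,\,-\tfrac l2+1,\dots,\tfrac l2,\qquad i=1,2,3.\tag{1}$$

**Theorem 2.3.** *Let the parameters be regular.*

*(a) If $\kappa>l-1$, then $\mathbb V$ is unitary.*

*(b) If $\kappa<l-1$, then $\mathbb V$ is irreducible and not unitary. It is dense, except possibly when $l=2$ and all $|a_i|=1/3$.*

*(c) Let $\mathbb V,\mathbb V'$ be as in (b), with the same $l$ and $p$. If $\mathbb V\sim\mathbb V'$, then $a_i'=\pm a_i$ for each $i$.*

Permuting the four points, we may assume in the proof of (a) and (b) that $\nu_4$ is maximal.

### 2.3. Tools from Hodge theory

Let $F$ be the Hodge filtration and $\theta=\operatorname{gr}\nabla$ the Higgs field. Let $\mathfrak g$ be the Lie algebra of the Zariski closure of the monodromy. The *top piece* is the smallest nonzero $F^i$. We list nonzero Hodge numbers starting from the top.

The local monodromies have finite order, so the variation extends over a compact branched cover of $\mathbb P^1$. We compute degrees of subbundles on that cover and divide by its degree. We use the following standard facts.

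- **(H1)** On any finite cover, a polarized complex variation is a direct sum of variations whose local systems are irreducible. On an irreducible local system, the Hodge filtration is unique up to shift [D2].
- **(H2)** The algebra $\mathfrak g$ is graded by the Hodge decomposition and contains $\theta$. This follows from semisimplicity and the theorem of the fixed part, applied to invariant tensors [D2].
- **(H3)** A $\theta$-stable subsheaf of the associated graded bundle has degree at most $0$ [Si]. In particular, $\deg F^i\ge0$.

Compactify $Y_z$ by the fibre $\overline Y$ of $\overline M_{0,l+4}\to\overline M_{0,4}$, whose boundary $D$ has normal crossings. A top form has *order* $e$ along a component $\{v=0\}$ if it is generically $v^e$ times a generator of $\Omega^l(\log D)$. The orders of $\omega$ are
$$\begin{cases}(j-1)(1-j\gamma)&\text{where $j\ge2$ points collide away from the $z_i$},\\ j\,(\mu_i-(j-1)\gamma)>0&\text{where $j\ge1$ points tend to $z_i$}.\end{cases}\tag{2}$$

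- **(H4)** The space $F^l$ is isomorphic to the space of forms $R\omega$ with all orders nonnegative, where $R$ is a symmetric regular function on $Y_z$. If one order of $R\omega$ lies in $(-1,0)$ and the others are nonnegative, its class lies in $F^{l-1}$. These statements follow from Hodge degeneration [Ti] and the pole order comparison [D1, II.3.13].

We also need that *the Hodge numbers are locally constant on the set of real parameters satisfying (C)*. To see this, recall that the graded pieces of $H^l$ are computed by the logarithmic forms of nonnegative order. Those of $H^l_c$ are computed by the forms of positive order. The sheaves computing $H^l$ at a nearby parameter lie between these two, $S_l$-equivariantly. So the isomorphism $\operatorname{gr}_FH_c^l\to\operatorname{gr}_FH^l$ factors through the nearby graded pieces. No Hodge number can decrease, and their sum is always $L$.

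### 2.4. A degree estimate

Let $E_s$ be the bundle spanned by $\omega,\dots,\nabla^{s-1}\omega$, and put $d_s=\deg E_s$.

**Lemma 2.4.** *If $p<1$, then $d_2<0$. Apart from this case, $d_s>0$ whenever $1\le s\le l$ and $s>\kappa+1$.*

*Proof.* The section $\omega\wedge\dots\wedge\nabla^{s-1}\omega$ has no zeros away from the cusps. Hence $d_s$ is the sum, over the three cusps, of the $s$ smallest exponents, minus $\binom s2$.

In (1), the $L-s$ largest exponents correspond to consecutive values of $u$. The mean $b_i$ of these values lies in $\{-\frac s2,-\frac s2+1,\dots,\frac s2\}$. Summing the quadratic (1) gives
$$d_s=\gamma(L-s)\min_bf(b),\qquad f(b)=\frac{sp}2+\frac{s(s-4)}4+\sum_{i=1}^3(b_i^2-a_ib_i).$$
For $s=2$ we have $f(0)=p-1$, which proves the first assertion.

Changing the signs of two of the $b_i$ amounts to permuting the $\nu_i$. Suppose that $b_1+b_2+b_3\ge s/2$, possibly after such a change. The integers $n_i=s/2-b_i$ are then nonnegative with sum at most $s$, and
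$$f(b)=\Bigl(s-\sum_{i=1}^3 n_i\Bigr)(s-1+p-\nu_4)+\sum_{i=1}^3n_i(n_i-1+\nu_i)>0.$$

Otherwise $sp/2-\sum a_ib_i$ is a linear form in $\nu_1,\dots,\nu_4$ with positive coefficients. The remaining term $s(s-4)/4+\sum b_i^2$ is nonnegative unless $s=2$ and $b=0$. In that last case $f=p-1$. ∎

Let $\eta$ generate the line $E_l^\perp\subset\mathbb V^*$. The sections $\eta,\dots,\nabla^{t-1}\eta$ span $E_{L-t}^\perp$, which has degree $d_{L-t}$. In particular, $\eta$ generates $\mathbb V^*$ under $\nabla$. Taking minors of the Wronskian shows that its exponents are the negatives of (1), up to translation.

Let $\bar\eta$ be the leading symbol of $\eta$ in $\operatorname{gr}_F\mathbb V^*$. Let $t$ be minimal with $\theta^t\bar\eta=0$. Then $\operatorname{gr}_FE_{L-t}^\perp$ is generically spanned by $\bar\eta,\dots,\theta^{t-1}\bar\eta$, so its saturation is $\theta$-stable. By (H3), $d_{L-t}\le0$.

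Let $k$ be the number of $j\in\{0,\dots,l-1\}$ with $j<\kappa$. Lemma 2.4 now gives
$$t\ge L-k\quad\text{if }p>1,\qquad\qquad t\ge L-2\quad\text{if }p<1.\tag{3}$$
There are at least $t$ nonzero Hodge numbers. If there are exactly $t$, then $\eta$ lies in the top piece of $\mathbb V^*$.

### 2.5. The Hodge filtration

**Proposition 2.5.** *If $\kappa>l-1$, then $F^l=\mathbb V$. If $\kappa<l-1$, the following hold.*

- *The Hodge numbers are $(h,1,\dots,1)$ with $1\le h\le l$, or $(1,2,1,\dots,1)$.*
- *The top piece of $\mathbb V$ contains $\omega$.*
- *The top piece of $\mathbb V^*$ is a line that generates $\mathbb V^*$ under $\nabla$. Its exponents are the negatives of (1).*

*Proof.* Let $e_i$ be the elementary symmetric functions of $t_1,\dots,t_l$.

*Case $p>1$.* All the orders (2) are positive. Where $j$ points tend to $\infty$, the function $e_i$ has a pole of order at most $\min(i,j)$. There $\omega$ has order $j(1+(\kappa+1-j)\gamma)$. For $j\le k$ this exceeds $j$. For $j>k\ge1$ it exceeds $k+(j-k)(1-j\gamma)>k$.

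Thus $e_0\omega,\dots,e_k\omega$ give $k+1$ independent classes in $F^l$. If $k=l$, we are done. Otherwise (3) forces the Hodge numbers to be $(k+1,1,\dots,1)$, and $\eta$ spans the top piece of $\mathbb V^*$.

*Case $p<1$.* Here $l\ge3$. We first show that $F^l=0$. Suppose $R\omega$ has nonnegative orders. Since $1-2\gamma,\mu_1,\mu_2,\mu_3<1$ and $\mu_4<2$, the function $R$ is a polynomial of degree at most one in each variable. So it is a combination of the $e_i$. Since $l\gamma>1$, it vanishes on $t_1=\dots=t_l$. Hence $R=0$.

The only negative order of $\omega$ is $(l-1)(p-1)\gamma>-1$. So $\omega\in F^{l-1}$, which is the top piece. There are two subcases.

*Suppose $\kappa>0$.* These parameters $(p,\nu)$ form a convex set. To compute the Hodge numbers we may therefore take $p$ and $\kappa$ close to $1$. Then the orders of $\omega$ at $\infty$ all exceed $1$, so $e_1\omega\in F^{l-1}$.

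Differentiating along $z(z-1)\partial_z+\sum t_a(t_a-1)\partial_{t_a}$ shows that $\nabla\omega$ lies in the span of $\omega$ and $e_1\omega$. Thus $E_2\subset F^{l-1}$. Since $d_2<0$, (H3) gives $\operatorname{rk}F^{l-1}\ge3$. Returning to the original parameters, (3) forces the Hodge numbers $(3,1,\dots,1)$, and $\eta$ spans the top piece of $\mathbb V^*$.

*Suppose $\kappa<0$.* The form $\omega^\vee$ with parameters $(-\gamma,1-\mu_i)$ has all orders positive. It gives a nonzero class in $F^l\mathbb V^*$, so $F^1\mathbb V\ne\mathbb V$.

Each $F^i$ with $1\le i\le l-1$ is therefore a proper subbundle containing $\omega$, and hence is not flat. By Griffiths transversality there are exactly $l$ nonzero Hodge numbers. Since $F^{l-2}\supset E_2$ and $d_2<0$, the bundle $F^{l-2}$ has rank $3$. So the Hodge numbers are $(2,1,1,\dots,1)$ or $(1,2,1,\dots,1)$. The top piece of $\mathbb V^*$ is spanned by $\omega^\vee$, and Lemma 2.2 applied to $\omega^\vee$ gives the remaining claims. ∎

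### 2.6. Proof of Theorem 2.3

If $\kappa>l-1$, the polarization is definite. This proves (a). Assume from now on that $\kappa<l-1$.

**Irreducibility.** On any finite cover, decompose $\mathbb V^*$ as in (H1). The top line lies in one summand and generates everything. So $\mathbb V$ is irreducible on every finite cover. Its invariant Hermitian form is unique up to a scalar and is indefinite, so $\mathbb V$ is not unitary. The determinant has finite order, so $\mathfrak g$ is an irreducible semisimple subalgebra of $\mathfrak{sl}_L$.

**Either $\mathfrak g=\mathfrak{sl}_L$ or $\mathfrak g$ preserves a nondegenerate bilinear form.** At a general point, write the Hodge decomposition from the top as $U_0\oplus U_1\oplus\cdots$. By irreducibility, $\theta$ is nonzero on each piece except the last. The degree zero subalgebra $\mathfrak g^0$ is a Levi subalgebra, and it acts irreducibly on $U_0$.

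Suppose $\mathfrak s=[\mathfrak g^0,\mathfrak g^0]$ is nonzero. It acts only on the unique piece of dimension greater than one. If that piece is $U_1$, then $\mathfrak s=\mathfrak{sl}(U_1)$. If it is $U_0$, then $[\mathfrak s,\theta]$ is a nonzero subspace of $\operatorname{Hom}(U_0,U_1)$. In both cases (L1) applies.

Suppose instead that $\mathfrak g^0$ is a Cartan subalgebra, so that $\dim U_0=1$. If all Hodge numbers are $1$, apply (L2) to $\theta$. Otherwise they are $(1,2,1,\dots,1)$. We have $U_1=\mathfrak g^{-1}U_0$ and $U_{i+1}=\theta U_i$ for $i\ge1$. So the fibre is irreducible under the Levi subalgebra generated by $\mathfrak g^0$ and $\mathfrak g^{\pm1}$. For this subalgebra the grading is the principal one, so the graded dimensions are palindromic. Hence $L=4$. Every proper irreducible subalgebra of $\mathfrak{sl}_4$ preserves a nondegenerate bilinear form.

**Excluding a bilinear form.** For $l=1$ there is nothing to prove. Let $l\ge2$ and suppose that $\mathfrak g$ preserves such a form. Then $\mathbb V\cong\mathbb V^*$ on a finite cover, and by (H1) the top pieces correspond. By Proposition 2.5, each set (1) is invariant under a reflection of $\mathbb R$.

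For $l=2$ this forces $|a_i|=1/3$. For $l\ge3$, let $\delta_0<\dots<\delta_l$ be the numbers $|u-a_i/2|$. The symmetry gives
$$\delta_2^2-\delta_0^2=\delta_l^2-\delta_{l-2}^2.$$
But $\delta_{j+2}-\delta_j$ is nondecreasing in $j$: it equals $1$ while the values of $u$ alternate sides of $a_i/2$, takes at most one value in $(1,2)$, and then equals $2$. So $\delta_{j+2}^2-\delta_j^2$ is strictly increasing, a contradiction. This proves (b).

**Proof of (c).** On a finite cover, $\mathbb V^*$ is isomorphic to $\mathbb V'^*$ or to $\mathbb V'$, and the top pieces correspond. The sets (1) for the two systems therefore agree up to translation and sign. Their variance is $\gamma^2\bigl(a_i^2\operatorname{Var}(u)+\operatorname{Var}(u^2)\bigr)$, which determines $a_i^2$. ∎

### 2.7. Relation with LKB representations

For generic parameters, $W_{3,l}$ is the coloured Lawrence representation on the twisted homology of $X_z$ [Koh, Ma]. With suitable orientation conventions, and up to a character, the dictionary is
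$$q^2=\mathbf e(\gamma),\qquad q^{2\lambda_i}=\mathbf e(\mu_i)\quad(i=1,2,3).\tag{4}$$

Traces on both sides are Laurent polynomials in $q$ and the $q^{\lambda_i}$. Under (C), both spaces have their generic dimension $L$ and commute with specialization. For $W_{3,l}$ this holds because $E$ maps the relevant weight space onto the preceding one. So under (C) the two representations have the same semisimplification. They are projectively isomorphic if both are semisimple, or if one is irreducible.

## 3. The four-holed sphere

Put $K=r-2$ and $\zeta=\mathbf e(1/r)$. In this section we allow all SU(2) colours $0\le c_i\le K$, with even sum $2\sigma$.

### 3.1. Normal form

The fusion rules show that a nonzero space $V=V(c_1,c_2,c_3,c_4)$ has dimension $L=l+1$, where
$$l=\min_i\{c_i,\ K-c_i,\ \sigma-c_i,\ K-\sigma+c_i\}.\tag{5}$$
The space is zero when this minimum is negative.

For $i=1,2,3$, consider the standard curve separating the points $i,4$ from the other two. Its colours, increased by one, are $m_i-l,\,m_i-l+2,\dots,m_i+l$ for an integer $m_i$ with $l<m_i<r-l$. They index an orthonormal eigenbasis of the Dehn twist. The ratio of the eigenvalues indexed by $x+1$ and $x-1$ is $\zeta^x$. Any two of the three twists generate the mapping class group.

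The following operations preserve the projective representation, and they preserve each $m_i$ up to $m_i\mapsto r-m_i$.

- Permuting the colours by the Klein four-group.
- Replacing two of the colours $c$ by $K-c$, that is, tensoring both with the invertible object.
- The Regge symmetry $c_i\mapsto\sigma-c_i$. It preserves the three colour ranges, and by the Racah formula [KR] it preserves the $6j$-symbols.

Use the second operation to make the minimum in (5) equal to some $c_i$ or $\sigma-c_i$. Then use at most one Regge symmetry and a permutation to arrange $l=\sigma-c_4$. We call this the *normal form*. In normal form put
$$(\lambda_1,\lambda_2,\lambda_3,\lambda_4)=(c_1,c_2,c_3,K-c_4),\qquad\nu_i=\lambda_i-l+1.$$
Then
$$\nu_i\ge1,\qquad\sum\nu_i=r-2(l-1),\qquad m_i\equiv\pm(\nu_i+\nu_4+l-1)\pmod r.\tag{6}$$

The space $V$ is a quotient of the space of quantum group homomorphisms from the module of colour $c_4$ to the product of the other three. Since $c_1,c_2,c_3\ge l$, that space embeds in $W_{3,l}$ at $q^2=\zeta$. Comparing dimensions gives $V=W_{3,l}$.

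Now $V$ is unitary, hence semisimple. By §2.7, its Galois conjugate under $\zeta\mapsto\zeta^s$ is the system $\mathbb V$ with
$$\gamma\equiv s/r,\qquad\mu_i\equiv s\lambda_i/r\pmod{\mathbb Z}.$$

### 3.2. Density and rigidity

**Theorem 3.1.** *Suppose $L\ge2$. Then $V$ is irreducible, and it is dense unless it is icosahedral. If $V\sim V'$ for another four-holed sphere at the same level, then $m_i'\equiv\pm m_i\pmod r$ for each $i$.*

*Proof.* **The case $l\ge3$.** Start with $\gamma=2/r$ and the $\nu_i$ of (6). Put $p=1/\gamma-l+1$, so that $\sum\nu_i=2p$. These parameters describe the conjugate with $s=2$.

If $\kappa>l-1$, the largest $\nu_i$ exceeds $1/\gamma$. Subtract $1/\gamma$ from it, and then double $\gamma$. The new $\nu_i$ are positive and sum to twice the new $p$. Each $\mu_i$ has been doubled modulo $\mathbb Z$. Repeat this step as long as $\kappa>l-1$. The process stops, because $p>0$ forces $(l-1)\gamma<1$.

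At the stage $\gamma=2^j/r$, all $\nu_i$ lie in $2^{1-j}\mathbb Z$, whereas $p$ does not, since $r$ is odd. So none of $p,\kappa,a_i$ is an integer, and the parameters are regular. Theorem 2.3(b), applied at the last stage, shows that $V$ is dense.

By Theorem 2.3(a) and (b), the last stage is the first $j\geq1$ for which the conjugate with $s=2^j$ is not unitary. If $V\sim V'$, this $j$ is the same for both. Finally, $\gamma a_i\equiv\pm2^jm_i/r\pmod{\mathbb Z}$, so Theorem 2.3(c) gives $m_i'\equiv\pm m_i$.

**Irreducibility for $l\le2$.** Each twist has simple spectrum. So an invariant subspace and its orthogonal complement are spanned by subsets of each of the three bases. In normal form, the basis vector of colour $c_1+c_2$ has no zero coordinate in a second basis, because its Racah sums consist of a single nonzero term (compare [KM]). The invariant summand containing this vector is therefore all of $V$.

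**The case $l=1$.** The eigenvalue ratios $\zeta^{\pm m_i}$ give the last assertion of the theorem.

Suppose $V$ is not dense. Its image is irreducible and generated by elements of odd order, so it is a finite polyhedral group. The twists then have order $3$ or $5$. By (6) and the oddness of $r$, each $\lambda_i/r$ lies in $\frac1{15}\mathbb Z$.

The fractional parts of the numbers $2^j\lambda_i/r$ sum to $1$ when $j=0$. If they sum to $1$ for some $j$, they sum to $1$ or $2$ for $j+1$. A sum of $2$ would give density by Theorem 2.3(b), taking these fractional parts as the $\mu_i$ and any rational $p>1$. So the sum is always $1$.

Consequently, in each binary position exactly one of the four numbers $\lambda_i/r$ has the digit $1$. These numbers are nonzero and their expansions have period four. Hence they are $\frac1{15},\frac2{15},\frac4{15},\frac8{15}$ in some order. Conversely, these parameters give the icosahedral entry $(\frac35,\frac13,\frac15)$ of Schwarz's list. Undoing the passage to normal form gives the two lists in Theorem A.

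**The case $l=2$.** Here $r\ge7$. The twists have eigenvalues proportional to $\zeta^{1-m_i},1,\zeta^{1+m_i}$, so they have projective order $r$.

Let $\bar m_i$ be the even one of $m_i$ and $r-m_i$. Since $\sum\nu_i=r-2$ is odd, one of the $\nu_i$ differs in parity from the other three. Call it $\nu_*$. The $\bar m_i$ are the three numbers $\nu+\nu_*+1$, as $\nu$ runs over the others. Therefore
$$\bar m_1+\bar m_2+\bar m_3=r+1+2\nu_*\ge r+3.\tag{7}$$

A proper closed irreducible subgroup of $PU(3)$ is monomial, finite primitive, or conjugate to $SO(3)$. We exclude each possibility.

- In the monomial case, some twist would permute the coordinate lines cyclically. It would have projective order $3$.
- In a finite primitive group, all elements have order at most $7$ [Bl]. Then $r=7$, and the $\nu_i$ are $1,1,1,2$. Theorem 2.3(b) with $p=5/2$ gives density.
- In $SO(3)$, the eigenvalues form a geometric progression in some order. This gives $3\bar m_i\equiv\pm1\pmod r$. By parity $\bar m_i=(r\pm1)/3$, contradicting (7).

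Now suppose $V\sim V'$. We may take all colours even, so that all $m_i,m_i'$ are odd. For each twist, the equivalence matches the three eigenlines. The cyclic differences of the exponents of the eigenvalues are $(m-1,\,m+1,\,-2m)$. The two differences adjacent to the middle line differ by $2$. Another line has this property only if $3m\equiv\pm1$ or $3m\equiv\pm3\pmod r$. Comparing the triples for $m$ and $m'$ leaves three possibilities.

1. The middle lines correspond. Then the equivalence is not a duality, $m=m'$, and all three colours correspond.
2. $3m\equiv\pm1\pmod r$ and $m=m'$.
3. $3\mid r$ and $\{\bar m,\bar m'\}=\{r/3-1,\,r/3+1\}$.

Suppose possibility 3 occurs for a curve $\alpha$. Then possibility 2 cannot occur for any curve. By (7) applied to $V$ and $V'$, possibility 3 cannot occur for all three curves. So possibility 1 occurs for some curve $\beta$, and the two curve operators of $\beta$ correspond.

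The curve operator of $\beta$ has simple spectrum and is tridiagonal in the $\alpha$-basis. It is now tridiagonal for two orderings of that basis with different middle vectors. Hence one $\alpha$-basis vector is an eigenvector of this operator, and so of both twists. This contradicts irreducibility. ∎

**Corollary 3.2.** *Let all colours be even. Suppose $V(a,b,x,z)\sim V(a,b,x',z')$ and these spaces have dimension at least $2$. Then either $(x',z')=(x,z)$, or $a=b$ and $(x',z')=(z,x)$.*

*Proof.* Put $\chi(y)=2\cos(\pi y/r)$ and $\chi_c=\chi(c+1)$. We have
$$\chi_{c_1}\chi_{c_4}+\chi_{c_2}\chi_{c_3}=\chi(L)\chi(m_1)+\chi(m_2)\chi(m_3),$$
and the two analogous identities. In normal form, $m_1=c_2+c_3-l+1$, and this is the product formula for cosines. The identities are preserved by the operations of §3.1.

For even colours $m_i\equiv L\pmod2$, so Theorem 3.1 gives $m_i=m_i'$. Hence the three numbers
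$$\chi_a\chi_b+\chi_x\chi_z,\qquad\chi_a\chi_x+\chi_b\chi_z,\qquad\chi_a\chi_z+\chi_b\chi_x$$
are unchanged when $(x,z)$ is replaced by $(x',z')$. For even $c$, the numbers $\chi_c$ are nonzero and have distinct absolute values. Thus both $\chi_x\chi_z$ and $\chi_x+\chi_z$ are unchanged, so $\{x,z\}=\{x',z'\}$. A nontrivial exchange forces $\chi_a=\chi_b$. ∎

## 4. The one-holed torus

**Proposition 4.1.** *The representation of a torus with one point of colour $c>0$ is dense.*

*Proof.* Put $N=(r-3)/2$ and $l=N-c/2$. We may assume $l\ge1$. Let $A$ be the Kauffman parameter, a primitive $2r$-th root of unity, and put $q=-A$.

Use the basis of small colourings [GM], in which the loop has colour $N-j$ for $0\le j\le l$. The meridian curve operator $\alpha$ has the distinct eigenvalues
$$\alpha_j=-q^{2j+1}-q^{-2j-1},$$
and the meridian twist has eigenvalues proportional to $q^{j(j+1)}$. The longitude operator $\beta$ has the same spectrum. Its entries $\beta_{j,j\pm1}$ are nonzero. The skein relations [BP] give
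$$\alpha^2\beta+\beta\alpha^2-(q^2+q^{-2})\alpha\beta\alpha=-(q^2-q^{-2})^2\beta,\tag{8}$$
and the same relation with $\alpha$ and $\beta$ exchanged.

The spectra and these two relations determine the pair up to conjugacy. Indeed, (8) forces $\beta$ to be tridiagonal, with zero diagonal except for $\beta_{00}=\operatorname{tr}\beta$. Put $B_j=\beta_{j,j-1}\beta_{j-1,j}$ and $B_{l+1}=0$. The diagonal of the second relation reads
$$B_j(\alpha_j-\alpha_{j-2})+B_{j+1}(\alpha_j-\alpha_{j+2})=-(q^2-q^{-2})^2\alpha_j\qquad(1\le j\le l).$$
Since $\alpha_j\ne\alpha_{j-2}$, this determines all the $B_j$. They are nonzero, as they are for the torus.

Now take $W_{3,l}$ with $q^{\lambda_i+1}=\sqrt{-1}$ for $i=1,2,3$. Normalize the Casimir element to act by $q^{\lambda+1}+q^{-\lambda-1}$ in highest weight $\lambda$. It vanishes on each of the three factors. The Askey–Wilson relations between the intermediate Casimirs $C_{12}$ and $C_{23}$ [Hu] therefore reduce to (8) and its partner. Both Casimirs have eigenvalues $\alpha_j$. On their eigenlines, the corresponding full twists act by $q^{2j(j+1)}$ up to a common scalar.

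So the squares of the two twists of the torus generate the same projective group as the pure braid group does on $W_{3,l}$. By (4), a Galois conjugate of $W_{3,l}$ has $\gamma=1/r$ and $\mu_1=\mu_2=\mu_3=\frac12-\frac1r$. In the notation of §2.2,
$$p=r-l+1,\quad\nu_1=\nu_2=\nu_3=\tfrac r2-l,\quad\nu_4=\tfrac r2+l+2,\quad\kappa=2l+1-\tfrac r2,\quad a_i=l+1.$$
These parameters are regular. Since $c>0$, we have $2l\le r-5$, so $\kappa<l-1$. Theorem 2.3(b) and §2.7 give density. ∎

## 5. All other surfaces

From now on we label points by *spins* $s=c/2\in\{0,\dots,N\}$, where $K=2N+1$. The product $a\otimes b$ contains once each $z$ with
$$|a-b|\le z\le\min(a+b,\,K-a-b).$$
In particular, $x\otimes x$ consists of $0,\dots,w(x)$, where $w(x)=\min(2x,K-2x)$. The map $w$ is a permutation of $\{0,\dots,N\}$. Put $x^*=w^{-1}(N)$.

**Lemma 5.1.** *Let $m(z)$ be the multiplicity of $z$ in a product of $k\ge2$ nonzero spins.*

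*(a) The support of $m$ is an interval $[z_0,z_1]$ with $z_0<z_1$. If $z_0>0$, then $m(z_0)=1$. If $z_1<N$, then $m(z_1)=1$.*

*(b) We have $m(0)\le m(1)$. If $k\ge3$, then $\sum_zm(z)\ge3$.*

*(c) If $k=3$, then $m$ does not equal $1$ at two consecutive points.*

*(d) On a sphere with nonzero spins and $\dim V\ge2$, every essential curve carries at least two consecutive spins.*

*Proof.* (a) This is clear for $k=2$. Multiply a product with support $J$ by a spin $s\ne0$. The endpoints of $z\otimes s$ move by at most one when $z$ moves by one. So the new support is an interval with at least two points. Its endpoints are
$$\operatorname{dist}(s,J)\quad\text{and}\quad K/2-\min_{z\in J}|K/2-s-z|.$$
If such an endpoint differs from $0$ and $N$, it arises from a single $z\in J$. That $z$ is an endpoint of $J$ different from $0$ and $N$. The claim follows by induction.

(b) A nonzero spin $s$ occurs in $1\otimes s$, which gives the first claim. A product of two nonzero spins has at least two summands, one of them nonzero, which gives the second.

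(c) By (5), on its support $m(z)-1$ is a minimum of affine functions of $z$, and the constant ones are positive. If this minimum vanished at two consecutive points, it would be negative at all others. This contradicts (b).

(d) The spins on the curve form the intersection of two intervals as in (a). If the intersection is a single point, that point is the maximum of one interval and the minimum of the other. Then (a) gives $\dim V=1$. ∎

We now prove Theorem A when $3g-3+n\ge2$, by induction on $g$ and then on $n$. The spins $s_1,\dots,s_n$ are nonzero and $\dim V\ge2$. We prove at the same time that $\dim V\ge3$.

### Step 1. Two curves and their blocks

Choose disjoint curves $\alpha,\beta$ as follows.

- If $g=0$, let $\alpha$ enclose the points $1,2$ and let $\beta$ enclose the points $3,4$.
- If $g=1$, take nonseparating curves bounding an annulus that contains only the point $1$.
- If $g\ge2$, take nonseparating curves whose union has connected complement.

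Cutting along $\alpha$ gives $V=\bigoplus_xV_x$. We call the nonzero summands *$\alpha$-blocks*. Let $\Gamma_\alpha$ be the group generated by the twists disjoint from $\alpha$. It acts on each block by the quantum representation of the cut surface. Define $\beta$-blocks and $\Gamma_\beta$ in the same way.

For each of the two curves, all blocks but at most one are dense. For a five-holed sphere this follows from Theorem 3.1, because the two icosahedral lists each consist of four distinct colours and are equal or disjoint. The blocks of a two-holed torus have a repeated colour, so they are not icosahedral. In the other cases, by induction, only the block of spin $0$ can fail to be dense. A non-dense block has finite projective image. It is irreducible unless $(g,n)=(2,0)$.

Form the bipartite graph that joins an $\alpha$-block to a $\beta$-block when they intersect nontrivially. *This graph is connected.* For $g\ge2$, each block of spin $x^*$ meets every block of the other curve.

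For $g\le1$, Lemma 5.1(a) shows that the edges are the lattice points $(x,y)$ of a rectangle satisfying
$$|x-y|\le u,\qquad v\le x+y\le K-v,$$
for some integers $u\ge1$ and $v\le N$. Take two such points with $x<x'$. If $y<y'$, one of $(x+1,y)$ and $(x,y+1)$ is again such a point. If $y>y'$, one of $(x+1,y)$ and $(x,y-1)$ is. Connectivity follows by induction on the distance.

### Step 2. An isolated dense block

Call a block *isolated* if it has dimension at least $2$ and is not related by $\sim$ to another block of the same curve. We find an isolated dense block $B=V_x$ with $x\ne0$.

*Case $g\ge2$.* We have
$$\dim V_x=\sum_{z\le w(x)}\dim V(\Sigma_{g-1};s_1,\dots,s_n,z).$$
Every term is positive, because $g-1\ge1$. So $V_{x^*}$ is strictly larger than all the other blocks. It is dense by induction.

*Case $g=1$, $n\ge3$.* Apply Lemma 5.1 to $s_1\otimes\dots\otimes s_n$. Then $\dim V_x=\sum_{z\le w(x)}m(z)$. Choose $x$ with $w(x)=z_0+1$. No other block has the same dimension unless $z_1=z_0+1<N$. In that case parts (a) and (b) give $m(z_0)=m(z_1)=1$, contradicting $\sum m(z)\ge3$.

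*Case $g=1$, $n=2$.* The blocks are $V(s_1,s_2,x,x)$. By Corollary 3.2, all blocks of dimension at least $2$ are isolated. Take $x=x^*$.

In genus $0$, Lemma 5.1(d) and connectivity show that some $\alpha$-block has dimension at least $2$.

*Case $g=0$, $n=5$.* Again all blocks of dimension at least $2$ are isolated, by Corollary 3.2. Suppose they are all icosahedral, for every numbering of the points. Then any three of the five colours are distinct and lie in one icosahedral list. Since the lists are equal or disjoint, five distinct colours would lie in a set of four. So after renumbering there is an isolated dense block.

*Case $g=0$, $n\ge6$.* Choose $x$ with $\dim V_x\ge2$. If $x=0$, replace it by $1$, using Lemma 5.1(a) and (b). Then $V_x$ is dense by induction. Suppose $V_x\sim V_{x'}$ with $x'\ne x$.

Let $J$ be the support of $s_5\otimes\dots\otimes s_n$. On the four-holed subsphere adjacent to $\alpha$ and containing the points $3,4$, the irreducible constituents of $V_x$ are the nonzero spaces $V(s_3,s_4,x,z)$ with $z\in J$. By Lemma 5.1(c) and (d), one of them has dimension at least $2$.

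Each constituent of dimension at least $2$ is related by $\sim$ to some $V(s_3,s_4,x',z')$ with $z'\in J$. Corollary 3.2 gives $s_3=s_4$, $z=x'$ and $z'=x$. In particular, $x\in J$. But then $V(s_3,s_3,x,x)$ is itself a constituent of dimension at least $2$. Applying the same conclusion to it gives $x=x'$, a contradiction.

### Step 3. From one block to the whole space

Let $\mathfrak g\subset\mathfrak{sl}(V)$ be the complexified Lie algebra of the closure of the image. Let $\mathfrak h\subset\mathfrak g$ be the corresponding algebra for $\Gamma_\alpha$. Both are reductive.

A unique simple ideal $\mathfrak s$ of $\mathfrak h$ maps onto $\mathfrak{sl}(B)$, and it is stable under $\Gamma_\alpha$. Suppose it acts nontrivially on another block $B'$. Then $B'$ is dense, and we obtain an equivariant isomorphism $\mathfrak{sl}(B)\cong\mathfrak s\cong\mathfrak{sl}(B')$. This gives $B\sim B'$, contrary to isolation. Hence $\mathfrak g$ contains $\mathfrak{sl}(B)$, acting by zero on $B^\perp$.

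In a decomposition of $V$ into irreducible $\mathfrak g$-modules, $\mathfrak{sl}(B)$ acts nontrivially on exactly one summand $W$. This summand contains $B$ and has multiplicity one. So every mapping class $f$ satisfies $fW=W$ or $fW\cap W=0$. Also, $W$ contains every dense block that it meets.

The block $B$ meets at least two $\beta$-blocks. For $g\le1$ this is Lemma 5.1(d), and for $g\ge2$ it was noted in Step 1. One of them is dense, so it lies in $W$. Thus $W$ is stable under both $\Gamma_\alpha$ and $\Gamma_\beta$, and it contains every irreducible block that it meets. If $(g,n)\ne(2,0)$, connectivity gives $W=V$.

If $(g,n)=(2,0)$, the same argument shows that $W$ contains the orthogonal complement of the vacuum vector. Then $\dim W>\frac12\dim V$, so $W$ is stable under the whole mapping class group. The vacuum line is not stable, since the $S$-matrix of a handle moves it. Again $W=V$.

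Thus $\mathfrak g$ is irreducible and contains a nilpotent of rank one. By (L1), it is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$.

### Step 4. Excluding the symplectic algebra

Suppose $(g,n)\ne(0,5),(1,2)$. Then $\dim B\ge3$ by induction. So $V$ is not self-dual under $\mathfrak{sl}(B)$, and $\mathfrak g=\mathfrak{sl}(V)$.

In the two remaining cases, blocks of different curves intersect in at most a line. The graph of Step 1 is connected and has at least two vertices on each side. So it has an edge whose two endpoints both have degree at least $2$. This gives two blocks of dimension at least $2$ that meet in a line. In particular, $\dim V\ge3$. Both blocks are irreducible and isolated.

If $\mathfrak g=\mathfrak{sp}(V)$, there is an antilinear map $I$ with $I^2=-1$ that commutes with all mapping classes up to scalars. It preserves every isolated irreducible block, and hence it preserves that line. But a complex line has no quaternionic structure. So $\mathfrak g=\mathfrak{sl}(V)$.

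Together with Theorem 3.1 and Proposition 4.1, this proves Theorem A. ∎

## 6. Proofs of the corollaries

Corollary B follows because dense and icosahedral representations are irreducible.

For Corollary C(1), put $r=k+2$. A nonzero genus zero space has an even number of odd colours. Replacing each odd colour $c$ by $K-c$ makes all colours even and preserves the projective representation. Now apply Theorem A.

For Corollary C(2), take integers $\lambda_i\ge l$ and a large prime $r$. At $q=\mathbf e(1/2r)$, the space $W_{n,l}$ is the space of the sphere with colours $\lambda_1,\dots,\lambda_n,\sum\lambda_i-2l$. It is dense by part (1).

Irreducibility is an open condition, and the dimension of the invariants in each $\operatorname{End}(W_{n,l})^{\otimes m}$ is upper semicontinuous. So at transcendental $q$, and likewise at generic parameters, the Zariski closure is reductive and has the same tensor invariants as $PGL(W_{n,l})$. It therefore equals $PGL(W_{n,l})$. ∎

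## References

- [AF] J. E. Andersen, J. Fjelstad, *Reducibility of quantum representations of mapping class groups*, arXiv:0806.2539.
- [BFM] P. Belkale, N. Fakhruddin, S. Mukhopadhyay, *Motivic factorization of KZ local systems and deformations of representation and fusion rings*, preprint, 2023.
- [BH] F. Beukers, G. Heckman, *Monodromy for the hypergeometric function ${}_nF_{n-1}$*, Invent. Math. 95 (1989).
- [BHMV] C. Blanchet, N. Habegger, G. Masbaum, P. Vogel, *Topological quantum field theories derived from the Kauffman bracket*, Topology 34 (1995).
- [Bl] H. F. Blichfeldt, *Finite collineation groups*, Univ. of Chicago Press, 1917.
- [BP] D. Bullock, J. Przytycki, *Multiplicative structure of Kauffman bracket skein module quantizations*, Proc. Amer. Math. Soc. 128 (2000).
- [CMS] F. Callegaro, D. Moroni, M. Salvetti, *Cohomology of affine Artin groups and applications*, Trans. Amer. Math. Soc. 360 (2008).
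- [D1] P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163, 1970.
- [D2] P. Deligne, *Un théorème de finitude pour la monodromie*, Progr. Math. 67, 1987.
- [DGS] R. Detcherry, P. Godfard, R. Santharoubane, *On the density and surjectivity of SO(3)-Witten–Reshetikhin–Turaev quantum representations*, arXiv:2607.09633.
- [FLW] M. Freedman, M. Larsen, Z. Wang, *The two-eigenvalue problem and density of Jones representation of braid groups*, Comm. Math. Phys. 228 (2002).
- [FR] P. Forrester, E. Rains, *A Fuchsian matrix differential equation for Selberg correlation integrals*, arXiv:1011.1654.
- [GM] P. Gilmer, G. Masbaum, *Integral lattices in TQFT*, Ann. Sci. École Norm. Sup. 40 (2007).
- [Go] P. Godfard, *Hodge structures on conformal blocks*, arXiv:2406.07459.
- [Hu] H.-W. Huang, *An embedding of the universal Askey–Wilson algebra into $U_q(\mathfrak{sl}_2)\otimes U_q(\mathfrak{sl}_2)\otimes U_q(\mathfrak{sl}_2)$*, Nuclear Phys. B 922 (2017).
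- [JK] C. Jackson, T. Kerler, *The Lawrence–Krammer–Bigelow representations of the braid groups via $U_q(\mathfrak{sl}_2)$*, Adv. Math. 228 (2011).
- [Ka1] N. Katz, *Gauss sums, Kloosterman sums, and monodromy groups*, Ann. of Math. Studies 116, 1988.
- [Ka2] N. Katz, *Exponential sums and differential equations*, Ann. of Math. Studies 124, 1990.
- [KM] G. Kuperberg, S. Ming, *On TQFT representations of mapping class groups with boundary*, arXiv:1809.06896.
- [Koh] T. Kohno, *Quantum and homological representations of braid groups*, in *Configuration spaces*, CRM Series 14, 2012.
- [Kor] J. Korinman, *Decomposition of some Witten–Reshetikhin–Turaev representations into irreducible factors*, arXiv:1406.4389.
- [KR] A. N. Kirillov, N. Reshetikhin, *Representations of the algebra $U_q(sl(2))$, $q$-orthogonal polynomials and invariants of links*, in *Infinite-dimensional Lie algebras and groups*, World Scientific, 1989.
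- [KS] T. Koberda, R. Santharoubane, *Irreducibility of quantum representations of mapping class groups with boundary*, Quantum Topol. 9 (2018).
- [LRW] M. Larsen, E. Rowell, Z. Wang, *The $N$-eigenvalue problem and two applications*, Int. Math. Res. Not. (2005).
- [LTV] A. Lacabanne, D. Tubbenhauer, P. Vaz, *Verma Howe duality and LKB representations*, arXiv:2207.09124.
- [LW] M. Larsen, Z. Wang, *Density of the SO(3) TQFT representation of mapping class groups*, Comm. Math. Phys. 260 (2005).
- [Ma] J. Martel, *A homological model for $U_q\mathfrak{sl}_2$ Verma modules and their braid representations*, Geom. Topol. 26 (2022).
- [Mi] K. Mimachi, *The connection problem associated with a Selberg type integral and the $q$-Racah polynomials*, arXiv:0710.2167.
- [Ro] J. Roberts, *Irreducibility of some quantum representations of mapping class groups*, J. Knot Theory Ramifications 10 (2001).
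- [Si] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).
- [Ti] K. Timmerscheidt, *Mixed Hodge theory for unitary local systems*, J. Reine Angew. Math. 379 (1987).
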